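\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\title{Asymptotic completeness and asymptotic fields\\ for relativistic atoms and molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Pf}{\noindent{\bf Proof.\ }}
\newcommand{\fin}{\hfill$\Box$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ba}{\mathbb{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sign}{\operatorname{sign}}
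\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\maketitle

\begin{abstract}
We consider any number of electrons with kinetic energy $\sqrt{p^2+m^2}$ and
Coulomb repulsion, in the Coulomb field of fixed point nuclei of subcritical
charge. We prove that Dollard's M{\o}ller operators exist in every channel and
are {\em asymptotically complete}. The result holds at all energies and for
every strength of the repulsion, with no hypothesis on thresholds or
eigenfunctions. Thus the $S$-matrix is unitary and there is no singular
continuous spectrum. In the field theory version, a corrected LSZ formula
converges strongly on all the $N$-electron sectors and defines free
relativistic fields $\psi_{out/in}$. Their vacua are exactly the bound states,
and the Hamiltonian is the sum of $H_0(\psi_{out/in})$ and of the energy of the
bound core.
\end{abstract}

\section{Introduction}

Coulomb forces decay too slowly for the ordinary M{\o}ller operators to exist.
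Dollard \cite{Do} restored them by adding a logarithmic phase to the free
evolution. Morchio and Strocchi \cite{MS} asked what this device implies for the
asymptotic condition of field theory. They showed that a Dollard reference
dynamics selects a group of asymptotic time translations. They also worked out
the non-relativistic field theory with Coulomb repulsion, where a corrected
Lehmann-Symanzik-Zimmermann (LSZ) formula converges strongly to free fields and
$H=H_0(\psi_{out/in})$.

These last two statements rest on asymptotic completeness. For quadratic kinetic
energy it is due to Sigal and Soffer \cite{SS1} and Graf \cite{Gr} for short
range forces. For Coulomb forces it is due to Enss \cite{En} for three bodies and to
Derezi\'nski \cite{De1} in general; see also \cite{SS2,DG}. The $N$-body proofs
use the fact that the velocity is a linear function of the momentum. This fails
in quantum electrodynamics, which is the motivation of \cite{MS}.

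For non-quadratic dispersion laws, completeness beyond two bodies is a long
standing problem; see \cite{DyG}, \cite[Sect.\,7.2]{BDN} and, recently,
\cite{IM}. Mourre estimates were obtained in \cite{De2,Ge} and the essential
spectrum of relativistic $N$-body operators in \cite{LSV}. Completeness is known
for dispersive charge transfer models \cite{Zi}, and for a three-body model with
short range forces at negative energy \cite{BS}. We know of no completeness
theorem for a relativistic atom with two or more electrons.

The aim of this paper is to prove {\em asymptotic completeness for the
relativistic Coulomb model of atoms and molecules \cite{He,LY}, for any number
of electrons and at all energies}, and to construct its asymptotic fields. The
result (Theorem \ref{main}) is that every state behaves for large times as a
superposition of states made of a bound core and of electrons in free
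relativistic motion, up to Dollard phases.

In Section 3 we construct the asymptotic velocities. The many-body vector field
of Graf is not available, and we use sums of one-body convex fields instead.
As in Lavine's theory \cite{La}, the repulsion then has a favourable sign.

Section 4 deals with the electrons of zero asymptotic velocity. We show that
they are bound, by an argument that needs no Mourre estimate, and that they
decouple from the long range field of the other electrons. The decoupling follows
Derezi\'nski's scheme \cite{De1}. It requires a new step, because the monotone
observable is no longer the time derivative of a position.

In Section 5 we show that the escaping electrons have distinct velocities, by a
relativistic form of the pseudo-conformal law \cite{GV}, and we complete the
proof. In Section 6 we obtain the LSZ formula and the decomposition
\begin{equation}
H=H_0(\psi_{out/in})+H^{core}_{out/in}.
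\end{equation}

The model contains no transverse photons and the nuclei do not move. The second
restriction is essential for our method, which uses the fact that the only
cluster able to bind is at rest.

\section{Dollard limits for relativistic atoms}

\subsection{The model and its M{\o}ller operators}

We take $\hbar=c=m=1$ and put
$$\om(p)=\sqrt{p^2+1},\qquad v(p)=p/\om(p),\qquad \bar p(u)=u/\sqrt{1-u^2}.$$
Thus $\bar p$, defined on the open unit ball $\Ba\subset\R^3$, is the inverse of
$v$. We write $\om_j=\om(p_j)$, $v_j=v(p_j)$. On $L^2(\R^{3N})$ let
\begin{equation}\label{H}
H=\sum_{j=1}^N\big(\om_j+W(x_j)\big)+\sum_{i<j}V_{ij},
\end{equation}
$$W(x)=-\sum_k\frac{z_k}{|x-a_k|},\qquad V_{ij}=\frac{\alpha}{|x_i-x_j|}.$$
The finitely many points $a_k$ are distinct, $0\le z_k<2/\pi$, and $\alpha>0$ is
arbitrary. We put $z=\sum_k z_k$ and $\La=\sum_j\om_j$. Kato's inequality
$|x|^{-1}\le\frac\pi2|p|$ \cite{He} and a partition of unity around the nuclei
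show that $H$ is a closed form on $H^{1/2}(\R^{3N})$, with
$c\La\le H+C\le C'\La$. Spin and statistics will be added in Section 6.

A channel is given by a subset $K\subset\{1,\dots,N\}$, the {\em core}, with
complement $K'$. Let $H_K$ be the Hamiltonian (\ref{H}) of the electrons in $K$,
and $\B_K$ the closed span of its eigenvectors ($H_\emptyset=0$,
$\B_\emptyset=\mathbb C$). The scattering space is
$\B_K\otimes L^2(\R^{3K'})$ and the reference dynamics is
\begin{equation}\label{UD}
U_D^K(t)=e^{-itH_K}\otimes\exp\Big(-it\sum_{j\in K'}\om_j
-i\,\sign t\,\ln|t|\;\gamma_K(v)\Big),
\end{equation}
$$\gamma_K(v)=\sum_{j\in K'}\frac{\alpha|K|-z}{|v_j|}
+\sum_{i<j,\ i,j\in K'}\frac{\alpha}{|v_i-v_j|}.$$

\begin{Theorem}\label{main}
1) For every $K$ the limits
$$\Omega^K_\pm=s\!-\!\lim_{t\to\pm\infty}e^{itH}U_D^K(t)$$
exist on $\B_K\otimes L^2(\R^{3K'})$.

\noindent 2) They are isometries with orthogonal ranges, and
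\begin{equation}
\bigoplus_K\Ran\Omega^K_\pm=L^2(\R^{3N}).
\end{equation}

\noindent 3) $e^{-itH}\Omega^K_\pm=\Omega^K_\pm
\exp\big(-it(H_K+\sum_{j\in K'}\om_j)\big)$. In particular the $S$-matrix is
unitary and $H$ has no singular continuous spectrum.
\end{Theorem}

Complex conjugation exchanges the two signs of $t$, so we only consider
$t\to+\infty$.

\subsection{Auxiliary dynamics}

The proof compares $H$ with a chain of {\em auxiliary Hamiltonians}
$$H(t)=H_\circ+I(t,x),\qquad t\ge t_0.$$
Here $H_\circ$ is obtained from (\ref{H}), for any $N$, by deleting some (or
none) of the terms $W(x_j)$, $V_{ij}$. The function $I$ is real, and
$|\partial_t^l\partial_x^\gamma I|\le C_{l\gamma}t^{-1-l-|\gamma|}$ for all
$l,\gamma$. A set $K$ is {\em isolated} if no $V_{ij}$ of $H_\circ$ links $K$ to
its complement.

Let $\G=H^{1/2}$, with dual $\G^*$, and $\D=D(H_\circ)$. Let $U(t)$ be the
propagator from the time $t_0$. Since
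$\frac{d}{dt}U^*H(t)U=U^*\partial_tI\,U$ has an integrable norm, $U(t)$ and its
inverse are uniformly bounded on $\D$, and hence on $\G$ and $\G^*$. We write
$$\psi_t=U(t)\psi,\quad \av{\Phi}_t=(\psi_t,\Phi\psi_t),\quad
D\Phi=\partial_t\Phi+i[H(t),\Phi],\quad u=x/t.$$
$O(a)$ denotes a form on $\G$ of norm at most $Ca$. Inequalities are between
forms on $\G$ and hold for large $t$. Appendix A justifies the use of $D$ and
shows that
\begin{equation}\label{reg}
\D\subset H^s\quad\mbox{for some }s>1/2.
\end{equation}

A {\em symbol of scale} $R\ge1$ is a function $a(x,p)$ with
$|\partial_x^\gamma\partial_p^\delta a|\le C_{\gamma\delta}R^{-|\gamma|}\La(p)$.
For its Weyl quantization $a^w$ we use the following standard facts
\cite[Ch.\,18]{Ho}:
\begin{equation}\label{calc}
a^w=O(1),\qquad i[\La,a^w]=(v\cdot\nabla_xa)^w+O(R^{-3}),
\end{equation}
\begin{equation}\label{Gar}
a\ge0\ \Rightarrow\ a^w\ge-CR^{-1}\La\qquad\mbox{(sharp G{\aa}rding)}.
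\end{equation}
If $a\ge0$ satisfies the symbol bounds without the factor $\La$, then
$a^w\ge-CR^{-2}$ (Fefferman-Phong). Operators multiply as their symbols up to a
relative error $R^{-1}$. Their product is $O(R^{-\infty})$ if the supports in
$x$ are at distance $cR$.

A family of forms $B(t)\ge0$ is {\em integrable} for $H(t)$ if
$\int^\infty\av{B(t)}_t\,dt\le C\|\psi\|_\G^2$.

\begin{Lemma}\label{abs}
Let $\Phi(t)=O(1)$ be symmetric and $0\le e\in L^1(dt)$.

\noindent i) If $D\Phi\ge B-e\La$ with $B\ge0$, then $B$ is integrable.

\noindent ii) Let $H_1(t),H_2(t)$ be auxiliary Hamiltonians with
$(H_2-H_1)\Phi=O(e)$. Assume $\pm D_1\Phi\le B$, with $B$ integrable for both.
Then $U_2^*\Phi U_1\psi$ converges in $\G^*$ for all $\psi\in\G$.
\end{Lemma}
\Pf For i), integrate $\frac d{dt}\av\Phi_t$. For ii), the derivative of
$(U_2\varphi,\Phi U_1\psi)$ is bounded by
$$(U_2\varphi,BU_2\varphi)^{1/2}(U_1\psi,BU_1\psi)^{1/2}
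+Ce\|\varphi\|_\G\|\psi\|_\G .$$
By the Schwarz inequality, its integral over $[T,\infty)$ tends to zero
uniformly for $\|\varphi\|_\G\le1$. \fin

\section{Asymptotic velocities}

\subsection{Propagation estimates}

Fix a smooth convex radial function $r$ on $\R^3$, vanishing for $|y|\le1$. We
require that its radial derivative increases strictly from $0$ to $1$ on
$[1,9]$, with positive derivative in the interior, and is constant afterwards.
The Hessian $r''$ then satisfies
\begin{equation}\label{hess}
r''(y)\ge c>0\ \ (2\le|y|\le8),\qquad
p\cdot r''(y)p=p_\perp^2/|y|\ \ (|y|\ge9),
\end{equation}
where $p_\perp$ is the component orthogonal to $y$. For an isolated set $K$ put
$$M_R=\sum_{j\in K}\big(\nabla r(x_j/R)\cdot p_j\big)^w,\qquad
\beta_R=\frac1R\sum_{j\in K}\frac{p_j\cdot r''(x_j/R)\,p_j}{\om_j}\ \ge0 .$$

\begin{Lemma}\label{mor}
Let $R(t)\ge1+2\max|a_k|$ and $0\le\dot R\le1$. Then, with $C$ independent of
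the function $R$,
\begin{equation}\label{mora}
DM_R\ge\tfrac12\beta_R^w-C\big(R^{-2}+\dot R^2/R+t^{-2}\big)\La .
\end{equation}
\end{Lemma}
\Pf Put $y_j=x_j/R$. A pair potential contributes
$$\alpha\,\big(\nabla r(y_i)-\nabla r(y_j)\big)\cdot(x_i-x_j)\,|x_i-x_j|^{-3},$$
which is non-negative by convexity. The nuclei contribute $O(R^{-2})$, because
$\nabla r(y_j)=0$ for $|x_j|\le R$, and $I$ contributes $O(t^{-2})$. By
(\ref{calc}), the rest has the symbol
$R^{-1}\sum_j(v_j-\dot Ry_j)\cdot r''(y_j)p_j$, up to $O(R^{-3})$. Now
$$\dot R\,y\cdot r''p\le\frac{p\cdot r''p}{2\om}
+\frac12\dot R^2\,\om\;y\cdot r''y,$$
and $y\cdot r''y$ is bounded. Eq.\,(\ref{Gar}) gives the result. \fin

Throughout, $\varrho=t^{2/3}$. For $R=\varrho$ the error in (\ref{mora}) is
$O(t^{-4/3})$.

The next statement is the relativistic counterpart of Graf's estimate
\cite{Gr}. For $0\le\chi\in C_0^\infty(\Ba\setminus0)$ put
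$$\mathcal E_j=\chi(u_j)\,|p_j-\bar p(u_j)|^2/\om_j .$$

\begin{Proposition}\label{graf}
For every auxiliary Hamiltonian the forms $t^{-1}\mathcal E_j^w+Ct^{-2}\La$ are
integrable. So are the forms $t^{-1}\chi(u_j)V_{ij}$, for the pairs present in
$H_\circ$.
\end{Proposition}
\Pf Let $\phi$ be smooth and non-decreasing, with $\phi(0)=0$,
$\phi'\in C_0^\infty(0,1)$, and $\phi'(|u|)>0$ on $\supp\chi$. Put
$X(u)=\phi(|u|)u/|u|$, $g'(s)=\phi'(s)s/\sqrt{1-s^2}$ and
$$\Phi=\sum_j\big(X(u_j)\cdot p_j-g(|u_j|)\big)^w .$$
Let $\parallel$ and $\perp$ refer to the direction of $u$. Up to $O(t^{-2})$,
$D\Phi$ is the sum of the one-particle terms with symbol
\begin{equation}\label{kin}
\frac1t\Big[\phi'\,(v_\parallel-|u|)(p_\parallel-|\bar p(u)|)
+\frac{\phi}{|u|}\frac{p_\perp^2}{\om}\Big]
\end{equation}
and of the pair terms
$\alpha(X(u_i)-X(u_j))\cdot(x_i-x_j)|x_i-x_j|^{-3}$. The latter are
non-negative, since $X$ is the gradient of a convex function. They exceed
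$cV_{ij}/t$ if $u_j\in\supp\chi$ and $|u_i-u_j|\le c$. If $|u_i-u_j|>c$, then
$V_{ij}/t\le Ct^{-2}$.

The symbol (\ref{kin}) need not be positive, since $v_\parallel$ depends on
$p_\perp$. Put $\om_0=(1+p_\parallel^2)^{1/2}$. For $|u|\in\supp\phi'$ and all
$p$,
$$\Big(\frac{p_\parallel}{\om_0}-|u|\Big)(p_\parallel-|\bar p|)\ge
c\,\frac{(p_\parallel-|\bar p|)^2}{\om_0},\qquad
\Big|v_\parallel-\frac{p_\parallel}{\om_0}\Big|\,\big|p_\parallel-|\bar p|\big|
\le C\,\frac{p_\perp^2}{\om}.$$
The first bound holds because $q/\sqrt{1+q^2}$ is strictly increasing with limits
$\pm1$. The second follows from
$\om_0^{-1}-\om^{-1}=p_\perp^2/(\om\om_0(\om+\om_0))$.

Take for $K$ the set of all particles. By (\ref{hess}), the $j$-th term of
$\beta_\varrho$ is at least $p_\perp^2/(t\om)$ when $|u_j|\in\supp\phi'$. Hence,
for large $C_1$, eqs.\,(\ref{Gar}), (\ref{mora}) give
$$D(\Phi+C_1M_\varrho)\ge\frac ct\sum_j\Big(\mathcal E_j^w
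+\chi(u_j)\sum_iV_{ij}\Big)-Ct^{-4/3}\La,$$
and Lemma \ref{abs} i) applies. \fin

\subsection{Comparison of two dynamics}

A real $f\in C_0^\infty(\Ba^N)$ is {\em regular} if $\nabla_jf=0$ for $u_j$ near
$0$, and $\nabla_if=\nabla_jf$ whenever $u_i=u_j$. We now construct limits of
the type introduced by Deift and Simon \cite{DS}.

\begin{Proposition}\label{ds}
Let $f$ be regular. Assume that the total potentials of $H_1(t)$ and $H_2(t)$
agree for $x/t$ in a neighbourhood of $\supp f$. Then $U_2^*f(x/t)U_1$ converges
strongly.
\end{Proposition}
\Pf Put $q_j=p_j-\bar p(u_j)$ and $X_j(u)=(\nabla\bar p(u_j))^{-1}\nabla_jf(u)$,
and let
$$\Phi=f(u)+\sum_j(X_j\cdot q_j)^w .$$
Then $(H_2-H_1)\Phi=0$. In the kinetic part of $D_1\Phi$, the derivative of $f$
cancels against that of the terms $\bar p(u_j)$. There remains the symbol
$$\frac1t\sum_{i,j}\big((v_i-u_i)\cdot\nabla_iX_j\big)\cdot q_j .$$
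On the support of a summand, $u_i$ and $u_j$ lie in a compact subset of
$\Ba\setminus0$. Choose $\chi=1$ on it. There
$$|v_i-u_i|\,|q_j|\le C\min(|q_i|,1)\,|q_j|\le C(\mathcal E_i+\mathcal E_j).$$

Since $X_i=X_j$ for $u_i=u_j$, a pair potential contributes at most
$Ct^{-1}(\chi(u_i)+\chi(u_j))V_{ij}$. If the pair is not present in both
Hamiltonians, then $|u_i-u_j|\ge c$ on $\supp f$ and the contribution is
$O(t^{-2})$, like those of $W$ and $I$. By Proposition \ref{graf} and Lemma
\ref{abs} ii), $U_2^*\Phi U_1\psi$ converges in $\G^*$ for $\psi\in\G$.

We also have $\|(X_j\cdot q_j)^wU_1\psi\|^2_{\G^*}\le
C\av{\mathcal E_j^w}_t+C/t$, which is integrable with respect to $dt/t$.
Moreover $\|D_1f(u)\|\le C/t$, so $U_2^*f(u)U_1\psi$ is a Lipschitz function of
$\ln t$. It therefore converges in $\G^*$. It is bounded in $\G$, so it converges in
$L^2$. \fin

Regular functions form an algebra. Given $u^0\in\Ba^N$, choose bump functions
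$\theta_w$ with small disjoint supports, equal to $1$ near the distinct values
$w$ of the $u^0_j$. Then $\prod_j\theta_{u_j^0}(u_j)$ is regular. By the
Stone-Weierstrass theorem the algebra is dense in $C_0(\Ba^N)$. Taking $H_1=H_2$
we get, for every auxiliary Hamiltonian, a projection valued measure $\E$ on
$\Ba^N$, the {\em distribution of the asymptotic velocities}, with
\begin{equation}
s\!-\!\lim_{t\to\infty}U(t)^*f(x/t)U(t)=\int f\,d\E,\qquad f\in C_0(\Ba^N).
\end{equation}

\noindent{\bf Remark 1.} For smooth $f$, $[H_\circ,f(x/t)]$ tends to zero in
norm. So $\int f\,d\E$ is bounded on $\D$ by $C\sup|f|$. By bounded pointwise
limits, $\E(\Delta)\D\subset\D$ for closed $\Delta$.

\smallskip\noindent{\bf Remark 2.} If $I=0$, then $\E$ commutes with $H_\circ$,
and $\E(\Ba^N)=1$. The latter follows from Lemma \ref{maxv}, applied to the
dense set of vectors $\varphi(H_\circ)\psi$ with $\psi$ of compact support.

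\smallskip\noindent{\bf Remark 3.} If $U_1(t)\psi_1-U_2(t)\psi_2\to0$, then
$\psi_1$ and $\psi_2$ have the same velocity distribution. Hence, if $f=1$ on a
compact set $\C$ in Proposition \ref{ds}, $\lim U_2^*U_1$ maps $\Ran\E_1(\C)$
unitarily onto $\Ran\E_2(\C)$.

\section{The electrons with zero asymptotic velocity}

Let $K$ be isolated and $Z_K=\{u\in\Ba^N:\ u_j=0\ \forall j\in K\}$. Fix a smooth,
radially increasing $\zeta$, with $\zeta=0$ for $|y|\le1/2$ and $\zeta=1$ for
$|y|\ge1$.

\begin{Lemma}\label{slow}
Let $\psi\in\D\cap\Ran\E(Z_K)$. For all large $R$,
\begin{equation}\label{sl}
\limsup_{T\to\infty}\frac1T\int_T^{2T}\sum_{j\in K}
\|\om_j^{-1/2}p_j\,\zeta(x_j/R)\,\psi_t\|^2\,dt\le C/R .
\end{equation}
Moreover, there is a sequence $t_n\to\infty$ such that
\begin{equation}\label{tn}
\sup\big\{\|M_R\,\psi_{t_n}\|_{\G^*}:\ R\ge t_n^{2/3}/4\big\}\to0 .
\end{equation}
\end{Lemma}
\Pf Let $S\le T$ be a large constant scale. The function
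$\zeta(x/S)^2-\zeta(x/2S)^2$ is supported where $2\le4|x|/S\le8$. So
(\ref{hess}), (\ref{Gar}) and (\ref{mora}) with $R=S/4$ give
$$\frac1T\int_T^{2T}\Big\langle\Big(\big[\zeta(x_j/S)^2-\zeta(x_j/2S)^2\big]
\frac{p_j^2}{\om_j}\Big)^w\Big\rangle_t\,dt\le C\Big(\frac ST+\frac1S\Big).$$
Summing over $S=2^lR\le\eps T$ gives the bound $C(\eps+1/R)$. The last term of
the telescopic sum is localized in $|x_j|\ge\eps T/2$. The part of $\psi_t$ in
this region tends to zero in $L^2$, by hypothesis, and hence in $\G$, by
(\ref{reg}). Letting $\eps\to0$ we get (\ref{sl}).

For $R\ge R_1$ the coefficients of $M_R$ vanish where $\zeta(x_j/R_1)\ne1$, so
$$\|M_R\psi_t\|_{\G^*}\le C\sum_{j\in K}
\|\om_j^{-1/2}p_j\zeta(x_j/R_1)\psi_t\|+C/R .$$
Eq.\,(\ref{tn}) follows from (\ref{sl}) with $R_1\to\infty$. \fin

\subsection{They form bound states}

\begin{Proposition}\label{bound}
For the Hamiltonian (\ref{H}), $\Ran\E(\{0\})$ is the closed span of the
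eigenvectors.
\end{Proposition}
\Pf Eigenvectors clearly belong to $\Ran\E(\{0\})$. By Remark 2 it is enough to
show that a vector $\psi\in\D\cap\Ran\E(\{0\})$ with continuous spectral measure
vanishes. Let $\mathbb M$ be the limit of the means $T^{-1}\int_T^{2T}dt$ along
an ultrafilter. It is invariant under translations of $t$.

Fix a set $K$, and let $n=|K'|$. Put $\Pi_\eps=\prod_{j\in K'}\theta(p_j/\eps)$,
with $\theta\in C_0^\infty$, $0\le\theta\le1$, $\theta=1$ near $0$. Every
potential in $H-H_K$ involves a particle of $K'$. Hardy's inequality in the
variable of that particle gives $\|\Pi_\eps(H-H_K-n)\|\le C\eps$. Hence
\begin{equation}\label{loc}
\|\Pi_\eps\psi_{t+s}-e^{-is(H_K+n)}\Pi_\eps\psi_t\|\le C\eps|s| .
\end{equation}
We claim that, for every compact operator $A$ on $L^2(\R^{3K})$,
\begin{equation}\label{cpt}
\lim_{\eps\to0}\mathbb M\,\|A\,\Pi_\eps\psi_t\|^2=0 .
\end{equation}
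It suffices to take $A=|\varphi\rangle\langle\varphi|$, with $\varphi$ either in
the continuous subspace of $H_K$ or an eigenvector.

In the first case we replace $t$ by $t+s$, use (\ref{loc}) and average over
$0\le s\le S$. This bounds the $\limsup$ in (\ref{cpt}) by
$\|S^{-1}\int_0^Se^{isH_K}A^*Ae^{-isH_K}ds\|\,\|\psi\|^2$, which vanishes as
$S\to\infty$ by Wiener's theorem. If $H_K\varphi=E\varphi$, then (\ref{loc})
gives
$$\|A\Pi_\eps\psi_t\|\le\|A\|\,\Big\|\frac1S\int_0^Se^{is(E+n-H)}\psi\,ds\Big\|
+C\eps S .$$
The first term vanishes as $S\to\infty$, because the spectral measure of $\psi$
has no atom. This proves (\ref{cpt}). Since $\psi_t$ is bounded in $\G$,
(\ref{cpt}) also holds for $A=A_K$, the characteristic function of
$\{|x_j|\le R,\ j\in K\}$.

Let $\delta>0$. The function $R\mapsto\mathbb M\|1(|x_j|\le R)\psi_t\|^2$ is
monotone and bounded. So there is an $R$ with
$\mathbb M\|1(R<|x_j|\le R')\psi_t\|^2\le\delta^2$ for all $j$ and all $R'$. For
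$R'>2R$ we then have
$$\psi_t=\sum_KA_K\prod_{j\in K'}\zeta(x_j/R')\,\psi_t$$
up to an error $C\delta$ in the seminorm $(\mathbb M\|\cdot\|^2)^{1/2}$. By
(\ref{sl}), inserting $\Pi_\eps$ on the left of the $K$-th term, and commuting it
through the $\zeta$'s, costs $o(1)$ as $R'\to\infty$. Thus
$$\|\psi\|\le C\delta+\sum_K(\mathbb M\|A_K\Pi_\eps\psi_t\|^2)^{1/2},$$
and (\ref{cpt}) gives $\|\psi\|\le C\delta$. \fin

\subsection{They decouple from the escaping electrons}

The escaping electrons exert on the core a force of order $t^{-2}$. To neglect
it one needs $|x_j|\le t^{1-\kappa}$ for some $\kappa>0$, while Section 3 only
gives $|x_j|=o(t)$. The two cutoffs $\sF$, $J$ below are those of Derezi\'nski
\cite{De1}. The correction $M'$ compensates for the difference between velocity
and momentum.

\begin{Proposition}\label{dec}
Let $H_i(t)=H_\circ+I_i(t,x)$, $i=1,2$, with $K$ isolated and
$$|I_1-I_2|\le Ct^{-2}\Big(1+\sum_{j\in K}|x_j|\Big).$$
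Then $U_2^*U_1\psi$ converges for every $\psi\in\Ran\E_1(Z_K)$.
\end{Proposition}
\Pf By Remark 1 we may assume $\psi\in\D$. Put
$$\lambda=t^{1/10},\qquad M=M_\varrho,\qquad e=\lambda^2\varrho^{-2}=t^{-17/15}.$$
Let $0<\eps<1/3$, and let $T$ be one of the $t_n$ of Lemma \ref{slow}, so large
that $\eps T^{1/10}\ge3$. For $t\ge T$ put $R=\eps T^{1/10}t^{9/10}$. Then
\begin{equation}\label{R}
R(T)=\eps T,\qquad 2/\lambda\le\dot R\le\eps,\qquad
\int_T^\infty Rt^{-2}dt=10\eps .
\end{equation}
The constants below do not depend on $\eps$ or $T$.

Choose a decreasing function $F$, equal to $1$ on $(-\infty,1]$ and to $0$ on
$[2,\infty)$, such that $\sqrt F$, $\sqrt{1-F}$ and $g=\sqrt{-F'}$ are smooth.
Define
$$\sF=F(\lambda M),\qquad G=\sum_{j\in K}\varrho\,r(x_j/\varrho),\qquad
y=G/R,\qquad J=\sqrt{1-F(y)}.$$

\smallskip\noindent{\em Step 1: $\sF$ almost decreases.} By Lemma \ref{fc},
$$D\sF=-\lambda\,g(\lambda M)\,(DM)\,g(\lambda M)+\dot\lambda MF'(\lambda M)+O(e).$$
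The second term is non-positive, and $DM\ge-Ct^{-4/3}\La$. Hence
\begin{equation}\label{DF}
D\sF\le Ce\La .
\end{equation}
The same bound holds for $F(\lambda(t_1)M)$, for any fixed $t_1\le t$.

\smallskip\noindent{\em Step 2: $J\sF J$ almost decreases, after a correction.}
Let $\eta=g(y)$ and
$$d=\sum_{j\in K}\nabla r(x_j/\varrho)\cdot v_j+\partial_tG-\dot Ry .$$
By (\ref{calc}) and Lemma \ref{fc},
\begin{equation}\label{DJ}
(DJ)\sF J+J\sF(DJ)=R^{-1}\sF^{1/2}(\eta^2d)^w\sF^{1/2}+O(e).
\end{equation}
Convexity and $r(0)=0$ give $\partial_tG\le0$. On $\supp\eta$ we have $y\ge1$ and
$|x_j|\le11R$ for $j\in K$. Also $|v-p|\le p^2/\om$. Therefore
\begin{equation}\label{mis}
\frac{\eta^2d}R\le\frac{\eta^2}R\Big(\sum_{j\in K}\nabla r(x_j/\varrho)\cdot p_j
-\dot R\Big)+\frac CR\sum_{j\in K}1(\varrho\le|x_j|\le11R)\frac{p_j^2}{\om_j}.
\end{equation}
To control the last sum, put $R_l=3\cdot2^{-l}R+\varrho/4$ and
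$$M'=\sum_{l\ge1}2^{-l}M_{R_l},\qquad b=\sum_{l\ge1}2^{-l}\beta_{R_l}.$$
Then $\varrho b$ is a symbol of scale $\varrho$. Since
$0\le\dot R_l\le\min(1,R_l/t)$, Lemma \ref{mor} gives
\begin{equation}\label{DM'}
DM'\ge\tfrac12b^w-C(e+Rt^{-2})\La .
\end{equation}
If $\varrho\le|x|\le11R$, choose $l$ with $|x|/8<3\cdot2^{-l}R\le|x|/4$. Then
$2\le|x|/R_l\le8$ and $2^{-l}/R_l\ge1/(12R)$. By (\ref{hess}), the last term of
(\ref{mis}) is thus at most $Cb$. So (\ref{Gar}) yields
$$R^{-1}(\eta^2d)^w\le R^{-1}\eta\,(M-\dot R)\,\eta+Cb^w+Ce\La .$$

We insert this in (\ref{DJ}) and commute $\sF^{1/2}$ with $\eta$, at the cost
$O(e)$. The first term is then non-positive, because $\sF(M-\dot R)\le0$ by
(\ref{R}). For the second term, Lemma \ref{fc} gives
$$b^w=\sF^{1/2}b^w\sF^{1/2}+(1-\sF)^{1/2}b^w(1-\sF)^{1/2}+O(e).$$
Since $b^w\ge-Ce\La$, we get $\sF^{1/2}b^w\sF^{1/2}\le b^w+Ce\La$. Together with
(\ref{DF}) and (\ref{DM'}) this shows that, for a large $C_1$,
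\begin{equation}\label{DPhi}
\Phi=J\sF J-C_1M'\quad\mbox{satisfies}\quad D\Phi\le C(e+Rt^{-2})\La .
\end{equation}

\smallskip\noindent{\em Step 3: a convergent approximation.} Each of the three
observables $\Psi=\sF,\ \Phi,\ -M'$ satisfies $D_1\Psi\le\tilde e\La$ and
$D_2\Psi=D_1\Psi+O(\tilde e)$, with $\tilde e=C(e+Rt^{-2})$. Hence
$B=2\tilde e\La-D_1\Psi$ dominates $\pm D_1\Psi$, and it is integrable for both
dynamics by Lemma \ref{abs} i). The same domination holds for the linear
combination
$$A=\sF-J\sF J=F(y)\,\sF+J[J,\sF].$$
On the support of $F(y)$ we have $|I_1-I_2|\le CRt^{-2}$, and
$\|[J,\sF]\|\le C\lambda/\varrho$. So $\|(I_2-I_1)A\|$ is integrable. By Lemma
\ref{abs} ii), $U_2^*AU_1\psi$ converges in $\G^*$. It is bounded in $\G$, so it
converges in $L^2$.

\smallskip\noindent{\em Step 4: the approximation is good.} We take expectations
in $\psi_t=U_1(t)\psi$. By (\ref{tn}) and (\ref{flow}),
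$\av{e^{isM}}_{t_n}\to\|\psi\|^2$ for every $s$. Hence
$\av{F(\lambda(t_1)M)}_{t_n}\to\|\psi\|^2$ for every fixed $t_1$. By Step 1,
$$\av{1-\sF}_{t_1}\le C\int_{t_1}^\infty e\,dt\to0\qquad(t_1\to\infty).$$
Next, $\av{M'}_t$ converges, by (\ref{DM'}), and its limit is $0$, by (\ref{tn}).
So (\ref{DPhi}) and (\ref{R}) give
$$\limsup_{t\to\infty}\av{J\sF J}_t\le\|J\psi_T\|^2+C_1|\av{M'}_T|
+C\eps+CT^{-2/15}.$$
At the time $T$, $J$ is supported where $\sum_{j\in K}|x_j|\ge\eps T$. Therefore
the right hand side is at most $2C\eps$ if $T=t_n$ is large.

Since $0\le1-A=(1-\sF)+J\sF J\le2$, we conclude that
$\limsup\|(1-A)\psi_t\|^2\le4C\eps$. As $\eps$ is arbitrary, Step 3 shows that
$U_2^*U_1\psi$ is Cauchy. \fin

\section{The escaping electrons}

\subsection{Their velocities are distinct}

For $n$ electrons let $V=\sum_{i<j}V_{ij}$ and
\begin{equation}\label{H'}
H^{rep}=\La+V,\qquad H'(t)=H^{rep}+\frac1t\sum_j\iota(x_j/t),
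\end{equation}
with a real $\iota\in C_0^\infty(\Ba\setminus0)$. Let $U'$, $\E'$ be the
propagator and the velocity distribution of $H'(t)$.

\begin{Proposition}\label{dist}
If $\C\subset(\Ba\setminus0)^n$ is compact and $i\ne j$, then
$\E'(\C\cap\{u_i=u_j\})=0$.
\end{Proposition}
\Pf Let $\psi\in\D\cap\Ran\E'(\C)$ and $\psi_t=U'(t)\psi$. Choose
$f=\prod_j\theta(u_j)$, with $\theta\in C_0^\infty(\Ba\setminus0)$ and $f=1$ on
$\C$. Take $\chi=1$ on $\supp\theta$. By Proposition \ref{graf} there is a
sequence $T\to\infty$ along which all $\av{\mathcal E_j^w}_T$ and
$\av{\chi(u_j)V_{ij}}_T$ tend to zero. Below, $o(1)$ refers to this sequence.

Let $E$ be large. Let $h\in C_0^\infty(\R)$, $0\le h\le1$, be equal to $1$ on
$[0,E]$. Put
$$\varphi_t=e^{-i(t-T)H^{rep}}\,h(H^{rep})\,f(x/T)\,\psi_T,\qquad t\ge T.$$
The vectors $f(x/T)\psi_T$ are bounded in $\D$, so
\begin{equation}\label{cut}
\|\varphi_T-f(x/T)\psi_T\|_\G\le CE^{-1/2}.
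\end{equation}
Here and below $C$ is independent of $E$ and $T$, while $C_E$ may depend on $E$.

By Lemma \ref{maxv} there is $w<1$ such that the part of $\varphi_t$ in
$\max_j|u_j|\ge w$ is $O(t^{-\infty})$, uniformly in $T$. This holds in $L^2$ and,
for a smooth cutoff, in $\G$, by interpolation with $\D$. Let
$\chi_1\in C_0^\infty(\Ba)$, $0\le\chi_1\le1$, be equal to $1$ near the closed ball of
radius $w$ and near the supports of $\theta$ and $\iota$.

The Lagrangian $L(u)=-\sqrt{1-u^2}$ is convex. Define
$$k(u,p)=\om(p)-\chi_1(u)\big(u\cdot p-L(u)\big),\qquad
Q(t)=t\Big(\sum_jk(u_j,p_j)^w+V\Big).$$
Then $0\le k\le3\om$. On the supports of $\theta$ and $\iota$, $k$ is comparable to
$|p-\bar p(u)|^2/\om$, with constants independent of $E$. By (\ref{Gar}),
(\ref{cut}) and the choice of $T$,
\begin{equation}\label{QT}
T^{-1}(\varphi_T,Q(T)\varphi_T)\le C/E+o(1).
\end{equation}

We now differentiate $Q$ along $H^{rep}$. Where all $\chi_1(u_j)=1$, the symbol
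of $Q$ is that of $tH^{rep}-x\cdot p+t\sum_jL(u_j)$. The potential drops out of the
derivative because $V+x\cdot\nabla V=0$. Since $\om-p\cdot v=-L(v)$, we obtain
\begin{equation}\label{DQ}
DQ=-\sum_j\Big(\chi_1(u_j)\big[L(v_j)-L(u_j)-\nabla L(u_j)\cdot(v_j-u_j)\big]\Big)^w
+Y+O(t^{-2}).
\end{equation}
Here $Y$ is the sum of an operator with a symbol of scale $t$ and of a function
bounded by $C_EV$. Both are supported where some $\chi_1(u_j)\neq1$, so
$(\varphi_t,Y\varphi_t)=O(t^{-\infty})$. The symbols displayed in (\ref{DQ}) are
bounded and non-negative. By the Fefferman-Phong inequality,
$\frac d{dt}(\varphi_t,Q\varphi_t)\le C_Et^{-2}$. Thus (\ref{QT}) and (\ref{Gar})
give, for all $t\ge T$,
\begin{equation}\label{rates}
(\varphi_t,V\varphi_t)+
\sum_j\big\|\big(\nabla\iota(u_j)\cdot(v_j-u_j)\big)^w\varphi_t\big\|^2\le\frac qt,
\qquad\frac qT\le\frac CE+o(1),
\end{equation}
with $q$ independent of $t$.

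It remains to restore $\iota$. Put $\ell=\ln(t/T)$ and
$\tilde\varphi_t=e^{-i\ell\sum_j\iota(u_j)}\varphi_t$. By (\ref{calc}) and
(\ref{rates}),
$$\|(i\partial_t-H'(t))\tilde\varphi_t\|\le\frac\ell t\sum_j
\big\|\big(\nabla\iota(u_j)\cdot(v_j-u_j)\big)^w\varphi_t\big\|
+\frac{C(1+\ell^2)}{t^2},$$
whose integral over $[T,\infty)$ is at most $C(q/T)^{1/2}+C/T$. With
(\ref{cut}), we get $\|\psi_t-\tilde\varphi_t\|\le CE^{-1/2}+o(1)$ for all $t\ge T$.

Finally, (\ref{rates}) gives
$\|1(|u_i-u_j|\le\delta)\tilde\varphi_t\|^2\le\delta q/\alpha$. Letting first
$t\to\infty$ and then $\delta\to0$, we find
$\|\E'(\{u_i=u_j\})\psi\|\le CE^{-1/2}+o(1)$. We conclude by letting $T\to\infty$
and then $E\to\infty$. \fin

\subsection{The Dollard phase}

\begin{Lemma}\label{dol}
Let $\gamma\in C_0^\infty(\R^{3n})$ be real, let $U_3$ be the propagator of
$H_3(t)=\La+t^{-1}\gamma(x/t)$, and let $U_4(t)=e^{-it\La-i\gamma(v)\ln t}$. Then
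$U_3^*U_4$ converges strongly to a unitary operator. The velocity distribution
of $U_4$ is the spectral measure of $v$.
\end{Lemma}
\Pf The identity
$$e^{i\xi\cdot u}-e^{i\xi\cdot v}=i\int_0^1e^{is\xi\cdot u}\,\xi\cdot(u-v)\,
e^{i(1-s)\xi\cdot v}ds$$
and the bound $\|[x,e^{i\xi\cdot v}]\|\le C|\xi|$ give, for $g\in C_0^\infty$,
\begin{equation}\label{uv}
\|(g(x/t)-g(v))\varphi\|\le\frac Ct\big(\|(x-tv)\varphi\|+\|\varphi\|\big)
\int|\hat g(\xi)|(1+\xi^2)\,d\xi .
\end{equation}
For both dynamics $\|D(x-tv)\|\le C/t$. So $\|(x-tv)U_i(t)\psi\|\le C\ln t$ for
$\psi\in D(x)$ and large $t$. By (\ref{uv}), the derivatives of $U_3^*U_4\psi$ and
$U_4^*U_3\psi$ are $O(t^{-2}\ln t)$ in norm. The last statement also follows
from (\ref{uv}). \fin

\subsection{Proof of Theorem \ref{main}}

Fix $K$ and a compact set $\C\subset(\Ba\setminus0)^{K'}$. Choose
$\theta_0,\tilde\theta_0\in C_0^\infty(\Ba)$ and
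$\theta_1,\tilde\theta_1\in C_0^\infty(\Ba\setminus0)$ as follows: $\theta_0=1$
near $0$; $\theta_1(u_j)=1$ near $\C$; $\tilde\theta_i=1$ near $\supp\theta_i$; the
supports of $\tilde\theta_0$ and $\tilde\theta_1$ are disjoint. Let $H^{rep}$
refer to the electrons of $K'$, and put
$$H_1(t)=H_K+H^{rep}+\sum_{j\in K'}\tilde\theta_1(u_j)
\Big(W(x_j)+\sum_{i\in K}\tilde\theta_0(u_i)V_{ij}\Big),$$
$$H_2(t)=H_K+H'(t),\qquad\iota(u)=\tilde\theta_1(u)\,(\alpha|K|-z)/|u| ,$$
with $H'(t)$ as in (\ref{H'}). For large $t_0$ these are auxiliary Hamiltonians,
and $K$ is isolated for both.

The function $f=\prod_{j\in K}\theta_0(u_j)\prod_{j\in K'}\theta_1(u_j)$ is
regular, and the potentials of $H$ and $H_1$ agree near its support. The pair
$H_1,H_2$ satisfies the hypothesis of Proposition \ref{dec}. We apply
Propositions \ref{ds} and \ref{dec} in both directions. It follows that
$\lim U_2(t)^*e^{-itH}$ preserves velocity distributions and maps
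$\Ran\E(\{0\}\times\C)$ unitarily onto
$$\Ran\E_2(\{0\}\times\C)=\B_K\otimes\Ran\E'(\C).$$
The last equality follows from Proposition \ref{bound}, since $U_2$ is a tensor
product.

Let $\mathcal V_K\subset(\Ba\setminus0)^{K'}$ be the open set where the $u_j$ are
distinct. By Proposition \ref{dist},
$\E(\{0\}\times(\C\setminus\mathcal V_K))=0$. Since $\C$ is arbitrary and
$\E(\Ba^N)=1$,
\begin{equation}\label{one}
\sum_K\E(\{0\}\times\mathcal V_K)=1 .
\end{equation}

Now let $\C\subset\mathcal V_K$, and choose $\gamma\in C_0^\infty$ equal to
$\gamma_K$ near $\C$. The potentials of $H'(t)$ and $H_3(t)$ agree near $\C$, and
every real $f\in C_0^\infty(\mathcal V_K)$ is regular. By Proposition \ref{ds} and
Lemma \ref{dol}, $\lim U'^*U_4$ maps $\Ran1_\C(v)$ unitarily onto
$\Ran\E'(\C)$. On $\B_K\otimes\Ran1_\C(v)$ we have
$U_D^K(t)=e^{-itH_K}\otimes U_4(t)$.

Composing these limits, $\Omega_+^K$ exists on $\B_K\otimes\Ran1_\C(v)$ and maps
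it onto $\Ran\E(\{0\}\times\C)$. As $\C$ exhausts $\mathcal V_K$, these domains
become dense in $\B_K\otimes L^2(\R^{3K'})$. Thus $\Omega^K_+$ exists, and its range is
$\Ran\E(\{0\}\times\mathcal V_K)$. The sets $\{0\}\times\mathcal V_K$ are
disjoint, so (\ref{one}) proves 1) and 2).

Finally, $U^K_D(t)^*U_D^K(t+s)$ converges strongly to
$\exp(-is(H_K+\sum_{j\in K'}\om_j))$, which is therefore the asymptotic dynamics
in the sense of \cite{MS}. This gives the interpolation formula in 3). Its
generator is absolutely continuous on the scattering space if $K'\ne\emptyset$,
and pure point otherwise. \fin

\section{Heisenberg asymptotic fields}

Let $\F=\bigoplus_N\F_N$ be the Fermi Fock space over $L^2(\R^3;\mathbb C^2)$,
with field $\psi$ and particle density $\rho(x)$. Let $H$ act on $\F_N$ by
(\ref{H}), let $H_0=d\Gamma(\om)$, and let $\B\subset\F$ be the closed span of the
eigenvectors of $H$, including the vacuum. For $\varphi\in\F_n$, $\chi\in\F_k$ put
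$$\varphi\wedge\chi=\binom{n+k}{n}^{1/2}P_a(\varphi\otimes\chi),$$
with $P_a$ the antisymmetrizer. For $\chi\in\B\cap\F_k$ define
$$\Omega_\pm(\varphi\otimes\chi)=\binom{n+k}{n}^{1/2}P_a\,
\Omega_\pm^K(\varphi\otimes\chi),$$
where $K$ consists of the last $k$ labels. Permutations exchange the mutually
orthogonal channels with the same $|K|$. Hence Theorem \ref{main} shows that
$\Omega_\pm:\F\otimes\B\to\F$ is unitary.

For a velocity $w$ we introduce the operator
$$\Gamma_t(w)=\alpha\int\frac{\rho(x)\,d^3x}{|w-x/t|}-\frac z{|w|}.$$
Up to a factor $|t|^{-1}$, it is the Coulomb energy of an additional electron at the point $tw$. It treats bound and
escaping electrons alike, so no knowledge of the channels enters the following
formula. A sum over the spin is understood.

\begin{Proposition}
1) For $f\in L^2$, the Heisenberg fields
\begin{equation}\label{lsz}
\psi^*_{LSZ}(f,t)=e^{itH}\int d^3p\,f(p)\,e^{-i\om(p)t}\,\psi^*(p)\,
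e^{-i\,\sign t\,\ln|t|\,\Gamma_t(v(p))}\,e^{-itH}
\end{equation}
converge strongly on every $\F_N$, for $t\to\pm\infty$, to
$$\psi^*_{out/in}(f)=\Omega_\pm(\psi^*(f)\otimes1)\Omega_\pm^* .$$

\noindent 2) The fields $\psi_{out/in}$ are canonical and free:
$$e^{itH}\psi^*_{out/in}(f)e^{-itH}=\psi^*_{out/in}(e^{i\om t}f).$$
The vectors annihilated by all $\psi_{out/in}(f)$ are exactly those of $\B$, and
they generate $\F$.

\noindent 3) $H=H_0(\psi_{out/in})+H^{core}_{out/in}$, where
$H^{core}_{out/in}=\Omega_\pm(1\otimes H|_\B)\Omega_\pm^*$ commutes with the
fields $\psi_{out/in}$ and has pure point spectrum.
\end{Proposition}
\Pf Let $t>0$, and give the label $0$ to the added electron. On $\Psi\in\F_N$ the
integral in (\ref{lsz}) acts as
$$\sqrt{N+1}\,P_a\,\Theta_t\,(e^{-i\om t}f\otimes\Psi),\qquad
\Theta_t=\exp\Big(-i\ln t\Big[\sum_{j=1}^N\frac\alpha{|v_0-x_j/t|}
-\frac z{|v_0|}\Big]\Big).$$
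The variables $v_0,x_1,\dots,x_N$ commute, so $\Theta_t$ is unitary. It is also
symmetric in the $x_j$. By completeness it suffices to apply $\Theta_t$ to
$e^{-i\om t}f\otimes U_D^K(t)(\varphi\otimes\chi)$, with $\chi$ an eigenvector.

By density we may replace $f\otimes\varphi$ by a smooth function of the momenta,
supported in a compact set where the velocities are distinct and non-zero. For
$j\in K$ the distribution of $x_j$ does not depend on $t$. So $x_j/t$ may be
replaced by $0$ in $\Theta_t$, with an error that tends to zero. For $j\in K'$ we
have $\|(x_j-tv_j)U_D^K(t)(\varphi\otimes\chi)\|=O(\ln t)$. We cut off the phase
smoothly outside the velocity support; its derivatives are bounded by powers of
$\ln t$. Then (\ref{uv}) allows us to replace $x_j/t$ by $v_j$.

After these replacements, $\Theta_t$ is exactly the factor by which the phase
(\ref{UD}) changes when an escaping electron is added. Hence
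$$\psi^*_{LSZ}(f,t)\,\Omega_+(\varphi\otimes\chi)\to
\Omega_+\big((f\wedge\varphi)\otimes\chi\big),$$
which is 1). The case $t<0$ is the same. Points 2) and 3) follow from the
unitarity of $\Omega_\pm$, from $\Omega_\pm(\mbox{vacuum}\otimes\chi)=\chi$, and from
$H\Omega_\pm=\Omega_\pm(H_0\otimes1+1\otimes H|_\B)$. \fin

\noindent{\bf Remark.} Without nuclei, $H$ is translation invariant and
(\ref{DQ}) shows that it has the same kind of dispersive behaviour as in the
model of \cite[Sect.\,5]{MS}. There are no bound states other than the vacuum:
the total momentum has absolutely continuous spectrum and
$i[H,x\cdot p]=\sum_jp_j^2/\om_j+V>0$, so the virial theorem excludes
eigenvectors. Point 3) then reads $H=H_0(\psi_{out/in})$, now with the
relativistic $H_0$.

\bigskip
\begin{center}{\Large\bf Appendix}\end{center}
\appendix

\section{Domains and commutators}

{\em Proof of (\ref{reg}).} By Hardy's inequality and interpolation,
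$$\La^{-1/2+\sigma}(H_\circ+C)\La^{-1/2-\sigma}$$
is a bounded analytic family for $|\mathrm{Re}\,\sigma|<1/2$. It is invertible at
$\sigma=0$, and therefore for small $\sigma>0$. So $(H_\circ+C)^{-1}$ maps $L^2$
into $H^{1/2+\sigma}$.

\medskip\noindent{\em Heisenberg derivatives.} Our observables are built from
smooth functions of $x$ and from operators $A=(X(x)\cdot p)^w$. The vector field
$X$ is smooth and bounded with its derivatives. It is tangent to the planes
$x_i=x_j$ of the pair potentials present, and $X_j=0$ when $x_j$ is near a
nucleus. (In Proposition \ref{dist} there are no nuclei.)

The flow $e^{isA}$ preserves $\G$. The derivative of $V_{ij}$ along it is bounded
by $CV_{ij}$. So $e^{-isA}H(t)e^{isA}$ is differentiable in $s$ as a form on
$\G$, and its derivative is the formal commutator. Replacing $A$ by
$(e^{isA}-1)/is$ and letting $s\to0$ justifies
$\frac d{dt}\av A_t=\av{DA}_t$ for $\psi\in\G$, and its bilinear versions. The
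same argument gives the virial theorem for the dilations used in the last Remark.

\begin{Lemma}\label{fc}
Let $M=M_\varrho$, $1\le\lambda(t)\le\varrho$, and $f'\in C_0^\infty(\R)$.

\noindent i) $f(\lambda M)$ is uniformly bounded on $\G$.

\noindent ii) Let $Y$ be the quantization of a sum of symbols $a(x)c(p_j)$, with
$a$ bounded and of scale $\varrho$, and $c$ a classical symbol of order at most $1$. Then
$[f(\lambda M),Y]=O(\lambda/\varrho)$. If $Y=a(x)$, this also holds in the
operator norms of $L^2$ and $\G$.

\noindent iii) If $f'=-g^2$ with $g\in C_0^\infty$, then
$$Df(\lambda M)=-\lambda\,g(\lambda M)(DM)g(\lambda M)+\dot\lambda Mf'(\lambda M)
+O(\lambda^2\varrho^{-2}).$$
\end{Lemma}
\Pf We first show that
\begin{equation}\label{flow}
\|e^{isM}\|\le C(1+|s|/\varrho)^3\qquad\mbox{on }\G\mbox{ and on }\G^*.
\end{equation}
Let $\sigma_s$ be the radius along the flow of $\nabla r$, and let $m$ be the
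radial derivative of $r$. The flow is the identity on $\sigma_0\le1$. Elsewhere
its Jacobian matrix has the eigenvalues $\sigma_s/\sigma_0\le1+|s|$ and
$m(\sigma_s)/m(\sigma_0)$. Since $m\ge0$ has a bounded second derivative,
$m'^2\le Cm$. So $m(\sigma_s)^{-1/2}$ is Lipschitz in $s$, and
$m(\sigma_s)/m(\sigma_0)\le C(1+|s|)^2$. The gradient of the logarithm of the
Jacobian determinant is then bounded by $C(1+|s|)^3$. This proves (\ref{flow}) on
$H^1$, and the rest follows by interpolation and duality.

Now write, with a Schwartz function $\tilde f$,
$$f(\lambda M)=f(0)+\int\tilde f(s)\,\frac{e^{is\lambda M}-1}{is}\,ds ,$$
and use
$$[e^{is\lambda M},Y]=i\lambda\int_0^se^{i(s-s')\lambda M}[M,Y]\,
e^{is'\lambda M}ds' .$$
By (\ref{flow}), $[f(\lambda M),Y]$ is at most $C\lambda$ times as large as
$[M,Y]$. For $Y$ as in ii), the symbolic calculus gives $[M,Y]=O(1/\varrho)$.
This proves ii). The choice $Y=(1+p^2)^{1/4}$, regarded as a map from $\G$ to $L^2$,
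proves i).

For iii), the same formula holds with $DM$ in place of $[M,Y]$, for the
derivative at fixed $\lambda$. Commuting $DM$ through the exponentials, and
through one factor $g$, gives iii), provided that $[M,DM]=O(\varrho^{-2})$. For
the kinetic terms and for $\partial_tM$ this follows from the symbolic calculus.
For $W$ and $I$ it is immediate. The pair terms are the second derivatives of
$V_{ij}$ along the flow. They are bounded by $C\varrho^{-2}V_{ij}$, because the
one-body field $X=\nabla r(\cdot/\varrho)$ has Lipschitz constant $C/\varrho$ and
$X\cdot\nabla X$ has Lipschitz constant $C/\varrho^2$. \fin

\section{The maximal velocity at bounded energy}

Bounds of the following type are standard for Schr\"odinger operators \cite{DG}.
We give a proof by exponential weights, which is insensitive to the Coulomb
singularities.

\begin{Lemma}\label{maxv}
Let $H=H_\circ$ and $h\in C_0^\infty(\R)$. There is $w_0<1$, depending only on $H$ and
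$\supp h$, such that for $w_0\le w_1<w_2$
$$\big\|1(|x_j|\ge w_2t)\,e^{-i(t-T)H}h(H)\,1(|x_j|\le w_1T)\big\|=O(t^{-\infty}),$$
uniformly in $1\le T\le t$.
\end{Lemma}
\Pf Choose $\tilde H=c_1(H+c_2)\ge\La$, and $E>1$ with $\tilde H\le E$ on
$\supp h$. The function $|v|=\sqrt{1-\om^{-2}}$ is concave in $\om$. So there are
$w_0<1$ and $b>0$ with
$$|v_j|\le w_0+b(\om_j-E)\le w_0+b(\tilde H-E).$$
For a unit vector $n$ and $0<\mu\le1/2$,
$$e^{\mu n\cdot x_j}He^{-\mu n\cdot x_j}=H+\om(p_j+i\mu n)-\om(p_j)
=H+i\mu\,n\cdot v_j+\mu^2Z,$$
with $Z$ uniformly bounded. The real part of the conjugate of
$-iH-\mu b(\tilde H-E)$ is therefore at most $\mu w_0+C\mu^2$. Hence, for
$\tau\ge0$,
\begin{equation}\label{ct}
\big\|e^{\mu n\cdot x_j}\,e^{-i\tau H}e^{-\mu b\tau(\tilde H-E)}\,
e^{-\mu n\cdot x_j}\big\|\le e^{\tau(\mu w_0+C\mu^2)}.
\end{equation}
Similarly, $\|e^{n\cdot x_j/2}e^{-isH}e^{-n\cdot x_j/2}\|\le e^{C|s|}$.

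Take $\tau=t-T$ and $\mu=k\ln t/t$, with $k$ fixed and $t$ large. Write
$h(H)=e^{-\mu b\tau(\tilde H-E)}h_t(H)$. The function $h_t$ is bounded, and its
derivatives are bounded by powers of $\ln t$. By Fourier transformation and the
last bound, $h_t(H)$ displaces $x_j$ by at most $\eps t$, up to an error
$O(t^{-\infty})$. This error remains negligible after multiplication by
$\|e^{-\mu b\tau(\tilde H-E)}\|\le t^{kbE}$.

For the main term, (\ref{ct}) bounds the part in the half space
$n\cdot x_j\ge(w_2-\eps)t$ by $Ct^{-k(w_2-w_1-2\eps)}$. Finitely many such half
spaces cover $\{|x_j|\ge w_2t\}$, and $k$ is arbitrary. \fin

\begin{thebibliography}{99}

\bibitem{BDN} S. Bachmann, W. Dybalski and P. Naaijkens, Lieb-Robinson bounds,
Arveson spectrum and Haag-Ruelle scattering theory for gapped quantum spin
systems, arXiv:1412.2970.

\bibitem{BS} M. Breeling and A. Soffer, Three-body dispersive scattering,
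arXiv:1901.09438.

\bibitem{DS} P. Deift and B. Simon, A time-dependent approach to the
completeness of multiparticle quantum systems, Comm. Pure Appl. Math. {\bf 30}
(1977) 573.

\bibitem{De1} J. Derezi\'nski, Asymptotic completeness of long-range $N$-body
quantum systems, Ann. Math. {\bf 138} (1993) 427.

\bibitem{De2} J. Derezi\'nski, The Mourre estimate for dispersive $N$-body
Schr\"odinger operators, Trans. Amer. Math. Soc. {\bf 317} (1990) 773.

\bibitem{DG} J. Derezi\'nski and C. G\'erard, {\em Scattering Theory of Classical
and Quantum $N$-Particle Systems}, Springer 1997.

\bibitem{Do} J.D. Dollard, Asymptotic convergence and the Coulomb interaction,
J. Math. Phys. {\bf 5} (1964) 729.

\bibitem{DyG} W. Dybalski and C. G\'erard, Towards asymptotic completeness of
two-particle scattering in local relativistic QFT, arXiv:1211.3393.

\bibitem{En} V. Enss, Long-range scattering of two- and three-body quantum
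systems, Journ\'ees \'Equations aux d\'eriv\'ees partielles (1989).

\bibitem{Ge} C. G\'erard, The Mourre estimate for regular dispersive systems,
Ann. Inst. H. Poincar\'e Phys. Th\'eor. {\bf 54} (1991) 59.

\bibitem{GV} J. Ginibre and G. Velo, On a class of nonlinear Schr\"odinger
equations II, J. Funct. Anal. {\bf 32} (1979) 33.

\bibitem{Gr} G.M. Graf, Asymptotic completeness for $N$-body short-range quantum
systems: a new proof, Commun. Math. Phys. {\bf 132} (1990) 73.

\bibitem{He} I. Herbst, Spectral theory of the operator
$(p^2+m^2)^{1/2}-Ze^2/r$, Commun. Math. Phys. {\bf 53} (1977) 285.

\bibitem{Ho} L. H\"ormander, {\em The Analysis of Linear Partial Differential
Operators III}, Springer 1985.

\bibitem{IM} A. Ishida and K. Merz, On wave operators for Hardy operators with
and without perturbations, arXiv:2610.08594.

\bibitem{La} R. Lavine, Commutators and scattering theory I. Repulsive
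interactions, Commun. Math. Phys. {\bf 20} (1971) 301.

\bibitem{LSV} R.T. Lewis, H. Siedentop and S. Vugalter, The essential spectrum of
relativistic multi-particle operators, Ann. Inst. H. Poincar\'e Phys. Th\'eor.
{\bf 67} (1997) 1.

\bibitem{LY} E.H. Lieb and H.-T. Yau, The stability and instability of
relativistic matter, Commun. Math. Phys. {\bf 118} (1988) 177.

\bibitem{MS} G. Morchio and F. Strocchi, Dynamics of Dollard asymptotic
variables. Asymptotic fields in Coulomb scattering, Rev. Math. Phys. {\bf 28}
(2016) 1650001.

\bibitem{SS1} I.M. Sigal and A. Soffer, The $N$-particle scattering problem:
asymptotic completeness for short-range systems, Ann. Math. {\bf 126} (1987) 35.

\bibitem{SS2} I.M. Sigal and A. Soffer, Asymptotic completeness of $N$-particle
long-range scattering, J. Amer. Math. Soc. {\bf 7} (1994) 307.

\bibitem{Zi} L. Zieli\'nski, Asymptotic completeness for multiparticle dispersive
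charge transfer models, J. Funct. Anal. {\bf 150} (1997) 453.

\end{thebibliography}

\end{document}
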